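\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[round]{natbib}

\def\Z{{\mathbb Z}}
\def\Wc{{\mathcal W}}
\def\Dc{{\mathcal D}}
\def\Gc{{\mathcal G}}
\def\ebf{{\mathbf e}}
\def\psf{{\mathsf p}}
\def\qsf{{\mathsf q}}
\def\csf{{\mathsf c}}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\adv}{adv}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gain}{gain}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotics of first-passage percolation on tubes\\ of growing width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Travel times along a tube $\Z\times[-K,K]^{d-1}$ of fixed width satisfy a central limit theorem. We determine how fast the width may grow with the distance $n$ for this to remain true. In every dimension $d\ge2$, the travel time is asymptotically Gaussian if and only if $K$ is of smaller order than the transversal fluctuation of the unrestricted geodesic over distance $n$. This proves a conjecture of Chatterjee and Dey in a sharp form, with no hypothesis on the limit shape or on the existence of exponents. We also give a rate of convergence that is uniform in the width, and show that the asymptotic variance of the tube vanishes as $K\to\infty$, which answers a question of Ahlberg.

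\medskip\noindent{\bf Keywords.} First-passage percolation, central limit theorem, transversal fluctuations, entropy.

\smallskip\noindent{\bf MSC 2020.} 60K35, 60F05.
\end{abstract}

\section{Introduction}

\citet{A15} showed that first-passage percolation on a tube regenerates, and deduced the classical limit theorems for its travel times. His regeneration event prescribes the weights on a whole cross-section, and so becomes extremely rare when the tube is wide. One expects 1-dimensional behaviour to set in much sooner, namely as soon as the geodesic feels the walls of the tube. In this paper we prove that Gaussian fluctuations appear exactly then.

\paragraph{Description of model}

Fix $d\ge2$, and give the edges of $\Z^d$ non-negative i.i.d.\ weights $\tau_e$. Let $m_\tau$ be the smallest point in their support and $p_c(d)$ the threshold for bond percolation. Our standing assumption is that
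\begin{equation}\label{ass}
P(\tau_e=m_\tau)<p_c(d)\quad\text{and}\quad\E e^{\lambda\tau_e}<\infty\ \text{ for some }\lambda>0.
\end{equation}
Write $T(\pi)$ for the weight of a path, $T(x,y)$ for the least weight of a path from $x$ to $y$, and $\mu=\lim\E T(0,n\ebf_1)/n>0$ for the time constant. For $K\in\{1,2,\ldots,\infty\}$, let $T_K(n)$ be the least weight of a path from $0$ to $n\ebf_1$ inside $\Z\times[-K,K]^{d-1}$. We measure the transversal fluctuation of the geodesic by its median,
$$
\Wc(n):=\min\big\{K\ge1:P\big(T_K(n)=T_\infty(n)\big)\ge1/2\big\}.
$$

\paragraph{Background}

For fixed $K<\infty$, \citet{A15} proved that the limits $\mu_K=\lim\E T_K(n)/n$ and $\sigma_K^2=\lim\Var T_K(n)/n>0$ exist, and that $(T_K(n)-\mu_Kn)/(\sigma_K\sqrt n)$ is asymptotically standard normal. He left open whether $\sigma_K\to0$.

\citet{CD13} obtained a central limit theorem for $K\le n^a$ with $a<1/(d+1)$, and for smaller $a$ under weaker moment conditions. They introduced the supremum $\gamma_F(d)$ of those $a$ for which the theorem holds at width $n^a$, and conjectured that it equals the transversal exponent $\xi(d)$, for all $d\ge2$ and weights with an exponential moment. They reached this exponent conditionally, assuming that the fluctuation and transversal exponents exist, that the limit shape is curved, and, for $d\ge4$, that the fluctuation exponent is positive.

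Later work on tubes includes the fluctuation lower bounds of \citet{DHHX20}, and a conditional central limit theorem for exponential weights in the plane due to \citet{DHO22}. Detailed fluctuation estimates are known for rotationally invariant models, where curvature is automatic \citep{BSS23,AB26}. We know of no published unconditional improvement of the exponent $1/(d+1)$.

\paragraph{Limit theorems on wide tubes}

Let $\chi$ denote a standard normal variable and $\sd$ the standard deviation.

\begin{thm}[Central limit theorem]\label{thm:main}
Let $d\ge2$, assume \eqref{ass}, and let $K_n\in\{1,2,\ldots,\infty\}$ be any sequence. Then
$$
\frac{T_{K_n}(n)-\E T_{K_n}(n)}{\sd T_{K_n}(n)}\stackrel{d}{\to}\chi\qquad\text{if and only if}\qquad\frac{K_n}{\Wc(n)}\to0.
$$
\end{thm}

In particular $\gamma_F(d)=\liminf\log\Wc(n)/\log n$. This is the conjecture of Chatterjee and Dey, in a form that does not presuppose the existence of $\xi(d)$.

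The next theorem is a version of Ahlberg's that is uniform in the width. Define the crossover length $L_K:=\max\{n:\Wc(n)\le K\}$, and set $s_K:=\sd T_\infty(L_K)$. Constants $c$ and $C$, and those implicit in $\asymp$, depend only on $d$ and the weight distribution unless otherwise indicated.

\begin{thm}\label{thm:unif}
Assume \eqref{ass}. For all large $K$ the length $L_K$ is finite, and for all $n\ge L_K$:
\begin{enumerate}[\quad a)]
\item $\sigma_K^2\asymp s_K^2/L_K$ and $\mu_K-\mu\asymp s_K/L_K$.
\item $|\E T_K(n)-\mu_Kn|+|\sd T_K(n)-\sigma_K\sqrt n|\le Cs_K$.
\item The Wasserstein-1 distance between $(T_K(n)-\mu_Kn)/(\sigma_K\sqrt n)$ and $\chi$ is at most $C(L_K/n)^{1/4}$.
\item $cK\le L_K\le CK^{d+1}$ and $\sigma_K^2\le C/\log K$.
\end{enumerate}
\end{thm}

\begin{remark}
By part \emph{d)}, the Gaussian range contains all $K_n=o(n^{1/(d+1)})$. The true order of $\Wc(n)$, predicted to be $n^{2/3}$ for $d=2$, is not determined here.
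\end{remark}

\paragraph{Outline of paper}

In Section~\ref{sec:scales} we attach to each length $\ell$ a time scale $S(\ell)$ and a width $W(\ell)$, and show that paths can be glued across width $W(\ell)$ at cost $O(S(\ell))$. The scale $S$ is forced to grow like a small power. It is therefore at first known to reflect true fluctuations only at certain `record' lengths. The main work, in Sections~\ref{sec:entropy} and~\ref{sec:regular}, is to show that every length is comparable to a record. The theorems are deduced in Sections~\ref{sec:tube} and~\ref{sec:converse}.

Several ideas have precedents. Regularised scales and their records are used by \citet{BSS23}. The counting of skeletons goes back to \citet{K86}, and our gluing is in the spirit of the work of \citet{C91} on critical first-passage percolation. Profiting from the many possible locations of a rare favourable region is a theme of \citet{JL24}. The `locks' of Section~\ref{sec:regular} stand in for Ahlberg's regeneration points, and are counted in a way reminiscent of \citet{BK89}. The dyadic decomposition in Section~\ref{sec:tube} follows \citet{CD13}.

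\section{Scales and gluing}\label{sec:scales}

We use the norm $\|Y\|:=\inf\{a>0:\E e^{|Y|/a}\le2\}$. Taking the maximum of $k$ variables increases it by a factor of at most $C\log 2k$. Besides Harris' inequality and the BK inequality \citep{BK85}, we need two estimates from \citet[Theorem 5.2 and Proposition 5.8]{K86}. For each $\epsilon>0$,
\begin{equation}\label{K1}
P\big(T(0,x)\le(\mu-\epsilon)k\text{ for some }x\text{ with }\|x\|_\infty=k\big)\le C_\epsilon e^{-c_\epsilon k}.
\end{equation}
If $P(\tau_e\le t)<p_c(d)$, then, with constants depending on $t$,
\begin{equation}\label{K2}
P\left(\begin{array}{c}\text{some self-avoiding path of $k$ edges from $0$}\\ \text{has fewer than $ck$ edges of weight $>t$}\end{array}\right)\le Ce^{-ck}.
\end{equation}

The \emph{level} of a vertex is its first coordinate. Paths are directed, and may repeat edges. A path $\pi$ from $x$ to $y$ has \emph{advance} $\adv(\pi)=y_1-x_1$ and \emph{excess} $X(\pi)=T(\pi)-\mu\adv(\pi)$. Likewise, $X(x,y)=T(x,y)-\mu(y_1-x_1)$ and $X_K(n)=T_K(n)-\mu n$. Subadditivity gives $\E X_K(n)\ge0$. The \emph{height} and \emph{gain} of $\pi$ are
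$$
\hgt(\pi):=\max_{\pi'}X(\pi')\quad\text{and}\quad\gain(\pi):=\max_{\pi'}\big(-X(\pi')\big),
$$
where $\pi'$ ranges over all subpaths, trivial ones included. Thus $\hgt\le X+2\gain$. Erasing loops increases neither excess nor height. The \emph{mirror image} of a path is obtained by reflecting the first coordinate and reversing the direction. It has the same advance and the opposite transversal displacement. A \emph{bridge} from $x$ to $y$ is a path whose levels lie in $[x_1,y_1]$.

\subsection{The two scales}

In this section $\ell,w\ge4$ and $M$ are powers of two. Constants $Q$ and $p$ will be fixed in Lemma~\ref{lma:pieces}, and $\alpha\in(0,1/2)$ in Section~\ref{sec:regular}. All three depend only on $d$.

Let $B(\ell,w)=[0,\ell]\times[0,w]^{d-1}$. The gain of a box is the largest gain of a path inside it. Let $G(\ell,w)\le\mu\ell$ be the smallest median of the gain of $B(\ell,w)$. Suppose $a\ge\max\{G(\ell,w),\mu\}$. An edge gains at most $\mu$, so a self-avoiding path with gain above $2ka$ has $k$ edge-disjoint subpaths with gain above $a$. By the BK inequality,
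\begin{equation}\label{gaintail}
P\big(\gain B(\ell,w)>2ka\big)\le2^{-k}.
\end{equation}

Call $(\ell,w)$ \emph{$a$-passable} if, with probability at least $p$, the box $B(\ell,w)$ contains a path of height at most $a$ whose endpoints differ by at least $w/4$ in some transversal coordinate. By \eqref{K1}, this forces $w\le C\ell$ when $a\le Q\mu\ell$. Let $G_\ell$ be the largest value of $G(\ell,2w)$ among those $w$ for which $(\ell,w)$ is $QG(\ell,2w)$-passable, or $0$ if there is no such $w$. Define
\begin{align*}
S(\ell)&:=\max\Big\{\mu\ell^\alpha,\ \max_{\ell'\le\ell}(\ell/\ell')^\alpha G_{\ell'}\Big\},\\
W(\ell)&:=2\max\{w:(\ell,w)\text{ is $QS(\ell)$-passable}\}.
\end{align*}
We call $\ell$ a \emph{record} if $S(\ell)=G_\ell$. If $2\ell$ is not a record, then $S(2\ell)=2^\alpha S(\ell)$. Both scales are non-decreasing, and for large $\ell$
\begin{equation}\label{basic}
\begin{gathered}
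S(M\ell)\ge M^\alpha S(\ell),\qquad S(\ell)=o(\ell),\qquad cS(\ell)\le W(\ell)\le C\ell,\\
G(\ell,W(\ell))\le S(\ell),\quad\text{with equality at records}.
\end{gathered}
\end{equation}
Indeed, $G_\ell=o(\ell)$ by \eqref{K1}, and a straight transversal path shows that $W\ge cS$. If $G(\ell,W)$ exceeded $S$, then $w=W/2$ would be allowed in the definition of $G_\ell$, giving $G_\ell>S$. At a record, the $w$ attaining $G_\ell$ satisfies $2w\le W$, which gives equality.

From now on $\ell$ is so large that $4QS(\ell)\le\mu\ell$. When $\ell$ is understood we write $S$ and $W$. For other large integers $n$, define $S(n)$ and $W(n)$ by rounding $n$ down to a power of two.

Cut a self-avoiding path $\pi$ into \emph{pieces} $\pi_i$ at scale $\ell$ as follows. A piece ends when its displacement first reaches $\ell/4$ forward, $\ell/4$ backward, or $W/4$ in a transversal coordinate. There are $N(\pi)$ such complete pieces, followed by an incomplete one.

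\begin{lma}\label{lma:pieces}
There is a random variable $Z\ge1$ with $\|Z\|\le C$ such that every self-avoiding path $\pi$ starting in $B(\ell,W)$ satisfies
$$
SN(\pi)+\sum_i\big(\hgt(\pi_i)+\gain(\pi_i)\big)\;\le\;C\Big(X(\pi)_++S\,\frac{\adv(\pi)_+}{\ell}+SZ\Big).
$$
\end{lma}

\begin{proof}
Consider the translates of $B(\ell,W)$ by $\frac\ell2\Z\times(\frac W2\Z)^{d-1}$. Each piece starts in the central part of one of them, and stays inside that translate. For given $N$, at most $C3^{dN}$ sequences of boxes arise. Fix such a sequence and integers $k_i\ge0$. By \eqref{gaintail} and the BK inequality, the probability that some path follows it with $\gain(\pi_i)>2k_iS$ whenever $k_i\ge1$ is at most $2^{-\sum k_i}$. The sum of these bounds over $\sum k_i\ge u$ is at most $4^{N+1}2^{-u/2}$. Hence, for some $Q_0=Q_0(d)$ and some $Z$ with an exponential tail, all paths satisfy
\begin{equation}\label{H}
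\sum_i\gain(\pi_i)\le(Q_0N+Z)S,\qquad H:=\sum_i\hgt(\pi_i)\le X(\pi)+2(Q_0N+Z)S.
\end{equation}

Set $Q=8Q_0$ and choose $p$ so that $2\cdot3^d(2p)^{1/4}\le1/2$. Call a complete piece \emph{low} if its height is at most $QS$. The pair $(\ell,W)$ is not $QS$-passable. So the probability that some path with $N$ complete pieces has $N/4+z$ low transversal ones is at most $C3^{dN}2^Np^{N/4+z}$. After enlarging $Z$, every path has at most $N/4+Z$ of them.

Backward pieces have height at least $\mu\ell/4\ge QS$. If $N_+$ is the number of forward pieces, we get $QS(\frac34N-N_+-Z)\le H$. Every piece has advance at least $-\hgt(\pi_i)/\mu$, so $N_+\ell/4\le\adv(\pi)+H/\mu$. Together,
$$
\tfrac34QSN\le2H+4QS\adv(\pi)/\ell+QSZ.
$$
Inserting \eqref{H} gives the bound on $N$, and then \eqref{H} gives the rest.
\end{proof}

\begin{lma}\label{lma:doubling}
With probability at least $p$, the box $B(\ell,W)$ contains a path of height at most $QS$ and advance at least $\ell/4$. Moreover, $S(2\ell)\le CS(\ell)$ and $W(2\ell)\le CW(\ell)$.
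\end{lma}

\begin{proof}
If the first claim failed, the count above with $2p$ in place of $p$ would bound low forward and low transversal pieces together by $N/4+Z$. Then \eqref{H} would give $X(\pi)\ge\frac12QSN-CSZ$. This contradicts $X(0,n\ebf_1)=o(n)$.

Let $w=kW$ with $k\ge1$, and cover $B(2\ell,2w)$ by translates of $B(\ell,W)$. With probability above $1-p$, all their variables $Z$ are at most $C\log2k$. Lemma~\ref{lma:pieces} then shows that $G(2\ell,2w)\le CS\log2k$. It also shows that $(2\ell,w)$ can be $a$-passable only if $k\le C(a/S+\log2k)$. Taking $a=QG(2\ell,2w)$ gives $k\le C$, whence $G_{2\ell}\le CS$. Taking $a=QS(2\ell)$ then gives the bound on $W(2\ell)$.
\end{proof}

\subsection{Gluing}

\begin{lma}\label{lma:boost}
Let $R$ be a box with at most $C\ell^d$ edges, and let $H$ be the least height of a path in $R$ from a set $U$ to a set $V$. If $P(H\le QS)\ge q$, then $\|H\|\le CS/q$.
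\end{lma}

\begin{proof}
First replace the weights by $\min\{\tau_e,t\}$, keeping $\mu$ fixed. Let $\mathcal A$ be the set of vertices reached from $U$ by paths in $R$ of height at most $a$. The event $\{\mathcal A=A\}$ depends only on edges with an endpoint in $A$. For $A\supset U$ disjoint from $V$, consider the event that a path in $R\setminus A$ of height at most $QS$ leads from a neighbour of $A$ to $V$. It is independent of $\{\mathcal A=A\}$. It contains $\{H\le QS\}$, as we may take the part of a path after its last visit to $A$. If both events occur, then $H\le a+t+\mu+QS$. Hence
$$
P(H>a+t+\mu+QS)\le(1-q)P(H>a).
$$
Undoing the truncation adds at most $\sum_{e\subset R}(\tau_e-t)_+$ to $H$. This sum has bounded norm for $t=C\log\ell\le CS$.
\end{proof}

\begin{prop}\label{prop:glue}
There is an integer $D\ge10$ with the following property. Let $X^*(x,y)$ be the least excess of a bridge from $x$ to $y$ in $\Z\times[0,W]^{d-1}$. Then, for large $\ell$,
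$$
u(\ell):=\big\|\max X^*(x,y)_+\big\|\le CS(\ell),
$$
where the maximum is over all $x,y$ in this tube with $0\le x_1\le\ell$ and $D\ell\le y_1\le2D\ell$.
\end{prop}

\begin{proof}
We choose a large constant $C'$ and then a large $M$, and set $D=\lceil C'\log M\rceil\le M/8$. Let $\ell'=\ell/M$, and take $\ell$ so large that $QS\le\mu\ell'$. Divide the tube into $n^{d-1}$ closed \emph{columns} of width $W(\ell')$. By Lemma~\ref{lma:doubling}, $n\le M^C$. Divide the columns into \emph{patches} of length $\ell'$, and measure displacements in patches.

We use two kinds of step. A \emph{link} leads from any vertex of a patch to any vertex of the patch $k$ places ahead in the same column, where $D\le k<2D$. Its excess is bounded by a variable of norm $u(\ell')$. A \emph{move} leads from some vertex of one given patch to some vertex of another, inside a given box. We require that it be possible with height at most $QS$ with probability at least $pM^{-C}$. By Lemma~\ref{lma:boost}, its excess is bounded by a variable of norm $C_MS$. A path of height at most $QS$ never goes back by more than $\ell'$, so the box need extend at most one patch before and after the two given ones. Translates, mirror images and transversal symmetries of moves are again moves.

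\emph{Changing column.} Let $1\le r\le n/8$. As $(\ell,W/2)$ is $QS$-passable, we may stop the corresponding path when one of its column indices has first changed by $r$. Choosing the most likely initial and final patches produces a move. Follow it by a link and by its reflection in the other transversal coordinates. The result shifts the column by $2r$ in any prescribed coordinate direction, and stays within $2r$ columns of its start. Also, two links through a common vertex lead to any adjacent column.

These steps lead from any column to the central one as follows. If $n<16$, links suffice. Otherwise, use links to reach distance $2$ from the boundary. From distance at least $2r$, where $r\le n/16$, at most $d$ shifts lead to distance at least $4r$. From distance at least $n/4$, one shift and two links per coordinate lead to the centre. Using also mirror images, we get from any column to any other in at most $C\log M$ steps inside the tube. Here $C$ does not depend on $D$, and each step advances by at most $M$.

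\emph{Advancing.} By Lemma~\ref{lma:doubling}, there is one column from which moves inside the tube are available with every advance $1\le k\le M/4$. A round consisting of such a move, a link, the mirror move and a link returns to this column. It can have any advance between $2D+2$ and $M/2+4D-2$. So any advance between $2D+2$ and $2DM$ is achieved in at most $CD$ rounds.

Now fix the patches of $x$ and $y$. Go to the special column, advance, and go to the column of $y$. Begin and end with a link, and put a link between any two moves. If $C'$ is large, the changes of column use at most half of the required advance, and the rounds supply the rest exactly. The links connect the random endpoints of the moves, so we obtain a bridge made of at most $CD$ steps. There are at most $M^C$ pairs of patches, so
$$
u(\ell)\le C(\log M)^2\big(u(\ell/M)+C_MS(\ell)\big).
$$
Fix $M$ with $C(\log M)^2\le M^\alpha/2$. Since $S(\ell/M)\le M^{-\alpha}S(\ell)$, the ratio $u/S$ stays bounded.
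\end{proof}

We refer to these paths as \emph{bridges at scale $\ell$}. In any tube of width at least $W(\ell)$, two points at transversal $\ell^\infty$-distance at most $kW(\ell)$ and longitudinal distance $n\ge kD\ell$, where $k\ge1$ is an integer, are joined by at most $n/\ell$ such bridges.

\begin{cor}\label{cor:upper}
For large $\ell$ and $n$ we have $W(M\ell)\ge cM^\alpha W(\ell)$ and $\Wc(n)\le CW(n)$. Moreover, $\|X_K(n)\|\le C_\epsilon S(n)$ whenever $\epsilon W(n)\le K\le\infty$.
\end{cor}

\begin{proof}
Let $k=\lfloor M^\alpha\rfloor$ and $y=kD\ell\ebf_1+kW(\ell)\ebf_2$. Then $\|X(0,y)_+\|\le CkS(\ell)\le CS(M\ell)$. By Lemma~\ref{lma:pieces}, with probability at least $1/2$ a geodesic to $y$ has at most $C$ pieces at scale $M\ell$. Hence $kW(\ell)\le CW(M\ell)$. It follows that $W(\ell)\le K$ for some $\ell\in[c_\epsilon n,n/D]$, and bridges at this scale bound $X_K(n)$ from above. Lemma~\ref{lma:pieces} at scale $n$ bounds it from below, and also bounds the number of pieces of the geodesic to $n\ebf_1$.
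\end{proof}

\begin{lma}\label{lma:highway}
For each large record $\ell$ there are $\ell^*\in[c\ell,3\ell]$ and $v\in\{0\}\times[0,W]^{d-1}$ such that
$$
P\big(X^*(v,v+j\ell^*\ebf_1)\le-jS\big)\ge c^j\quad\text{for all }j\ge1.
$$
\end{lma}

\begin{proof}
With probability at least $1/2$, the box $B(\ell,W)$ contains a path of excess at most $-S$. It then contains such a bridge. Use patches at scale $\ell/M$, for a new large constant $M$. With probability at least $M^{-C}$ the bridge joins two given patches. Concatenate a link, this bridge, a link, a bridge for the mirror image of this event, and a link. The result joins some $v$ to $v+\ell^*\ebf_1$. The links have norm at most $CM^{-\alpha}S$, so their total excess is at most $S$ with probability at least $1/2$. All these events are decreasing. Harris' inequality gives the claim for $j=1$, and then for all $j$.
\end{proof}

\section{An entropy argument}\label{sec:entropy}

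Making $k$ local improvements along a geodesic naively costs a factor $e^{-Ck}$ in probability. We show that polynomially many improvements can be had at polynomial cost, provided that the geodesic has only polynomially many possible pasts.

Let $\omega=(\omega_t)_{t\in\Z}$ be independent random elements. A \emph{switch at time $t$} is a measure-preserving involution of $\omega_t$, taken from a fixed countable family. The family contains the identity, called the \emph{idle} switch. If $U$ is a set of switches at distinct times, then $\omega^U$ denotes the result of applying them, and $|U|$ the number that are not idle.

\begin{prop}\label{prop:entropy}
For every $\kappa>0$ there is $\delta\in(0,1/6)$ such that the following holds for all large $m$. Let $A_1,\ldots,A_m$ be countably valued functions of $\omega$, and let $Y$ be a real function of $\omega$. For $1\le t\le m$, let $\theta_t$ be a switch at time $t$ determined by $(\omega_{\le t},A_t)$. Assume that the expected number of idle $\theta_t$ is at most $m/3$, and that on an event $\Gc$ of probability at least $1-\delta$, for all $t$:
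\begin{enumerate}[\quad a)]
\item $A_{\le t}$ belongs to a list of at most $m^\kappa$ sequences determined by $\omega_{\le t}$.
\item $\theta_t$ belongs to a list of at most $m^\delta$ switches determined by $(\omega^{\theta_t}_{\le t},A_t)$.
\item $A_t(\omega^U)=A_t(\omega)$ and $Y(\omega^U)\le-|U|$ for every $U\subset\{\theta_1,\ldots,\theta_m\}$.
\end{enumerate}
Then $P(Y\le-m^\delta)\ge m^{-1/\delta}$.
\end{prop}

\begin{proof}
Constants here depend only on $\kappa$. Replace $A_t$ by a symbol $\dagger$ from the first failure of \emph{a)} on, and set $A_t=\dagger$ for $t\notin[1,m]$. Make $\theta_t$ idle if $A_t=\dagger$ or \emph{b)} fails. Nothing changes on $\Gc$, and on average at least $m/2$ switches are not idle. In addition, the conditional entropy now satisfies $\mathrm H(A_{\le t}\mid\omega_{\le t})\le C\log m$ for all $t$.

\emph{Schemes.} Let $k=\lfloor\frac12\log_4m\rfloor$. At stage $j\le k$ we consider the intervals $(u,u+r]$, $u\in\Z$, with $r=4^j$. The \emph{data} of such an interval are $\Dc=(\omega_{\le u+2r},A_{\le u+r})$. We obtain $\Dc^U$ by applying $U$ to the first component only. A \emph{scheme} consists of two probability kernels on non-empty sets of switches at distinct times in the interval. They are an encoder $\psf(U\mid\Dc)$, which uses only the switches $\theta_t$, and a decoder $\qsf(U\mid\Dc)$. With $U$ drawn from the encoder, the \emph{cost} is
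$$
\csf:=\log\frac{\psf(U\mid\Dc)}{\qsf(U\mid\Dc^U)}.
$$
Let $e^f$ and $e^{f'}$ be the densities of $\Dc$ and $\Dc^U$ with respect to the product of the law of $\omega_{\le u+2r}$ and counting measure. This reference measure is invariant under switches, and $f(\Dc)=\log P(A_{\le u+r}\mid\omega_{\le u+2r})$, evaluated at the realised values. The posterior law $\bar\qsf$ of $U$ given $\Dc^U$ is another decoder. By Bayes' formula, its cost $\bar\csf$ satisfies
\begin{equation}\label{posterior}
\bar\csf=f'(\Dc^U)-f(\Dc)\quad\text{and}\quad\E e^{\bar\csf-\csf}=\E[\qsf/\bar\qsf]\le1.
\end{equation}
From now on, probabilities and expectations include an average over $u\in\{0,\ldots,m-1\}$. Shifting $u$ by $2r$ changes its law by $O(m^{-1/2})$ in total variation. All costs $\csf$ below are at most $C\log m$, and $|U|\le2^k$. So the total error from such shifts, over all stages, is $o(1)$.

\emph{Many stages are calm.} Put $f_0(\Dc):=\log P(A_{\le u-r}\mid\omega_{\le u})$, and note that $f_0(\Dc^U)=f_0(\Dc)$. We have
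$$
f(\Dc)-f_0(\Dc)\le\eta:=\log\frac{P(A_{\le u-r}\mid\omega_{\le u+2r})}{P(A_{\le u-r}\mid\omega_{\le u})}.
$$
Here $\E e^{-\eta}\le1$, so $\E\eta_-\le1$, and
$$
\E\eta\le\iota_j:=\frac1m\sum_{t=1}^m\big[\mathrm H(A_{\le t}\mid\omega_{\le t+r})-\mathrm H(A_{\le t}\mid\omega_{\le t+4r})\big].
$$
The average $\E[f(\Dc)-f_0(\Dc)]$ telescopes in $u$, and is $O(r\log m/m)$. Therefore $\E|f(\Dc)-f_0(\Dc)|\le2\iota_j+3$. The sum $\sum_j\iota_j$ telescopes in $j$, and is at most $Ck$. So there is a constant $R\ge40$ for which at least half of the stages $j<k$ are \emph{calm}, meaning that
$$
P\big(|f(\Dc)-f_0(\Dc)|>R/4\big)\le0.001.
$$

\emph{Construction.} At stage $0$ the encoder takes $U=\{\theta_{u+1}\}$. The decoder guesses uniformly from the list in \emph{b)} together with the idle switch, so $\csf\le\delta\log m+1$.

An interval $(u,u+4r]$ has two children, $(u,u+r]$ and $(u+2r,u+3r]$, whose data $\Dc_1,\Dc_2$ are functions of its own. Switches in the second child do not affect $\Dc_1$. Draw $U_1$ and $U_2$ from the children's encoders, independently given the data, and draw $z$ uniformly from $\{1,2\}$. Call the stage \emph{cheap} if $P(\bar\csf>R)\le0.1$. There are three cases.

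\emph{(i) Neither cheap nor calm.} The encoder returns $U_z$. The decoder guesses $z$ uniformly and applies $\qsf_z$. The cost is $\csf_z$.

\emph{(ii) Calm but not cheap.} The encoder again returns $U_z$. Call the data of the first child \emph{marked} if $f'-f_0>R/2$ there. Since $P(f'(\Dc_1)>f(\Dc_1)+R/4)\le e^{-R/4}$, the data $\Dc_1$ are marked with probability at most $0.002$. On the other hand, by \eqref{posterior}, $\Dc_1^{U_1}$ is marked if $\bar\csf_1>R$ and $f(\Dc_1)-f_0(\Dc_1)\ge-R/4$. Using the second part of \eqref{posterior}, with probability at least $0.09$ it is marked and $\csf_1\ge1$.

The decoder guesses $z=1$ with probability $3/4$ if it sees a mark, and with probability $1/2$ otherwise. It then applies $\qsf_z$. Compared with case (i), $\E\csf_+$ decreases by at least
$$
\tfrac12\big(0.09\log\tfrac32-0.002\log2\big)>0.01.
$$

\emph{(iii) Cheap.} The encoder returns $U_1\cup U_2$ if $\bar\csf_1,\bar\csf_2\le R$, and $U_z$ otherwise. The decoder chooses uniformly among three options. It applies $\qsf_1$; or it applies $\qsf_2$; or it draws a set from $\bar\qsf_1$, undoes it, draws a set from $\bar\qsf_2$, and returns the union. The cost is at most $2R+\log3$ for a union, and at most $\csf_z+\log\frac32$ otherwise. Hence $\E\csf_+$ increases by at most $2R+2$.

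In all three cases $P(|U|\ge1)$ and $\E\log(1+|U|)$ are at least their averages over the two children. In case (iii), a union with $|U|\ge1$ therefore has probability at least $1/4$. For integers $a,b\ge0$ with $a+b\ge1$ we have $1+a+b\ge\frac43\sqrt{(1+a)(1+b)}$. So each cheap stage increases $\E\log(1+|U|)$ by at least $\frac14\log\frac43$.

\emph{Conclusion.} If $b$ stages are cheap, then at stage $k$
$$
0\le\E\csf_+\le\delta\log m+2+(2R+2)b-0.01(k/2-b).
$$
For small $\delta$ this forces $b\ge ck$. Thus $\E\log(1+|U|)\ge ck$, and since $|U|\le2^k$ we get $P(|U|\ge m^c)\ge2c$. Take $\delta\le c$, and fix $u$ such that $P(\Gc,|U|\ge m^\delta)\ge c$. On $\Gc$, by \emph{c)}, $\Dc^U$ equals $\hat\Dc(\omega^U)$, where $\hat\Dc$ denotes the data formed from the original functions $A_t$. Since $\csf\le C\log m$ and switches preserve the measure,
$$
c\le m^C\sum_U\E\Big[\qsf\big(U\mid\hat\Dc(\omega^U)\big)\mathbf 1_{\{Y(\omega^U)\le-m^\delta\}}\Big]=m^CP(Y\le-m^\delta).\qedhere
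$$
\end{proof}

\section{Regular growth of the scales}\label{sec:regular}

Let $\delta$ be given by Proposition~\ref{prop:entropy} with $\kappa=5d$, and fix $\alpha:=\delta/4$.

\begin{prop}\label{prop:records}
For every large $\ell$ there is a record in $[c\ell,\ell]$.
\end{prop}

Give each edge a \emph{spare weight} $\tau_e'$, an independent copy of $\tau_e$. Our switches exchange $\tau_e$ and $\tau_e'$ on a set of edges. Give each edge also an independent uniform label, and break ties between paths by their sums of labels. Geodesics are then unique, and their subpaths are geodesics. We assign each edge to the larger of the levels of its endpoints.

\subsection{Switching edges}

\begin{lma}\label{lma:infinite}
There are infinitely many records.
\end{lma}

\begin{proof}
Let $r=\lceil\log^2m\rceil$, let $\gamma$ be the geodesic from $0$ to $mr\ebf_1$, and let $\omega_t$ consist of the variables at levels in $((t-1)r,tr]$. Let $A_t$ be the first vertex of $\gamma$ at level $tr$. The part of $\gamma$ up to $A_t$ is the geodesic to $A_t$ in the half-space $\{x_1\le tr\}$. It is therefore determined by $(\omega_{\le t},A_t)$. By \eqref{K1}, $\gamma\subset[-m^2,m^2]^d$ with probability tending to one, which gives \emph{a)}.

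Choose $\epsilon>0$ with $P(\tau_e\le m_\tau+2\epsilon)<p_c(d)$. Among the last $r$ edges of $\gamma$ before $A_t$, let $\theta_t$ switch the first one with $\tau_e'\le\tau_e-\epsilon$. By \eqref{K2} and the independence of the spare weights, such edges exist for all $t$ with probability tending to one. Lowering weights on a geodesic leaves it a geodesic. So \emph{b)} holds with a list of $r+1$ switches, and \emph{c)} holds for $Y=(X_\infty(mr)-CS(mr))/\epsilon$. Here $C$ is chosen, using Corollary~\ref{cor:upper}, so that $P(Y>0)\le\delta/2$.

Comparing Proposition~\ref{prop:entropy} with the tail bound of Corollary~\ref{cor:upper} gives $m^\delta\le CS(mr)\log m$. Hence $S(\ell)/\ell^\alpha$ is unbounded.
\end{proof}

\subsection{Switching boxes}

Suppose, for a contradiction, that Proposition~\ref{prop:records} fails. We will repeat the last argument with switches that save time of order $S(\ell_0)$, for a record $ell_0$. Two things now need proof: that the geodesic passes many such switches, and that they alter it only locally.

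We choose large constants $g_0$, $J$, $C_0$, $r_0$ and $m$, in this order, with $J$ a power of two. Finally we let $\ell_0\to\infty$ along records whose ratio to the next record tends to zero. Such records exist by Lemma~\ref{lma:infinite} and our supposition. Put
$$
\ell=J\ell_0,\qquad s=S(\ell)=J^\alpha S(\ell_0),\qquad g=g_0s.
$$
For each fixed $\lambda\ge1$ we eventually have $S(\lambda\ell)\le\lambda^\alpha s$.

\emph{Slab} $i$ consists of the levels in $(4D\ell(i-1),4D\ell i]$, and we write $z_i=4D\ell i\ebf_1$. For $\nu\le13m^3$, Corollary~\ref{cor:upper} gives
\begin{equation}\label{top}
\|X(0,z_\nu)\|\le Cm^{3\alpha}s.
\end{equation}
So we can fix $\nu\in[11m^3,12m^3]$ such that
\begin{equation}\label{nu}
\E X(0,z_{\nu+1})\ge\E X(0,z_\nu)-s.
\end{equation}
Let $\gamma$ be the geodesic from $0$ to $z_\nu$. A path is \emph{$h$-optimal} if its weight is within $h$ of the minimum for its endpoints.

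Divide space into closed columns of width $W(\ell)$. By Lemma~\ref{lma:pieces}, $\gamma$ stays within $m^4$ columns of the axis, except with a probability that vanishes as $m\to\infty$. A \emph{site} is the intersection of a slab with one of these columns. Counting levels from the left of the slab, a site contains five sets in a row: its level $1$; three translates $B^-,B,B^+$ of $B(\ell,W(\ell))$ starting at levels $D\ell$, $2D\ell$ and $3D\ell$; and its level $4D\ell$. We name a site by its middle box $B$. Its switch acts on the edges of $B$, and turns $\omega$ into $\omega^B$.

A path \emph{retreats} if it has a subpath of advance $-\ell$. Only boundedly many environments occur below as $\ell_0\to\infty$, and each has the original law. By \eqref{K1}, with probability tending to one, no path from $0$ with advance $O(\ell)$ and excess at most $\mu\ell/2$ retreats in any of them. As $s=o(\ell)$, this covers all $40g$-optimal paths that we consider. We discard the exceptional event, which changes the estimates below by $o(1)$.

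For a finite set $V$, consider the paths with both ends in $V$ that stay within distance $\ell$ of the interval of levels spanned by $V$. We say that they \emph{compete in $V$}, and let $-\Phi(V)$ be their least excess. Any path with both ends in $V$ that does not retreat competes in $V$.

A site is \emph{glued} if every vertex in one of its five sets is joined to every vertex in a later one by a bridge inside the site with excess at most $g$. It is \emph{ready} in $\omega$ if:
\begin{enumerate}[\quad(R1)]
\item It is glued in both $\omega$ and $\omega^B$.
\item In $\omega$, every non-retreating path from $B^-$ to $B^+$ with no edge in $B^\pm$ has excess at least $-g$.
\item In $\omega^B$, we have $\Phi(B)\ge100g$. Any two paths competing in $B$ with excess at most $-\Phi(B)+50g$ share an edge, and the self-avoiding ones stay within $C_0$ columns of $B$.
\end{enumerate}
Readiness depends only on the variables in the slab.

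\begin{lma}\label{lma:plant}
Fix a site in a slab with i.i.d.\ weights $\omega^0$. Form $\omega$ by resampling the weights in $B^\pm$ and drawing spare weights. With probability at least $0.99$, $\omega^0$ is \emph{good} in the following sense. The site is glued in $\omega^0$, and with conditional probability at least $\rho=\rho(J)>0$ it is ready in $\omega$ and $\gain B^\pm\ge100g$.
\end{lma}

\begin{proof}
Let $\phi(t)$ be the probability, given $\omega^0$, that $\Phi(B)\ge t$ in $\omega^B$. Apply Lemma~\ref{lma:pieces}, Proposition~\ref{prop:glue} and Markov's inequality. For large $g_0$, not depending on $J$, the following hold together with probability at least $0.995$. In $\omega^0$ the site is glued and $\Phi(B^-\cup B^+)\le g$, which implies (R2). The conditional probability of (R1) is at least $1/2$. Finally, $\phi(100g)\le1/8$.

By Lemma~\ref{lma:highway} at $\ell_0$, a freshly sampled box has gain at least $t_*:=J^{1-\alpha}s/4$ with probability at least $c^J$. In particular $\phi(t_*)\ge c^J$. For large $J$, there must be $t\in[100g,t_*-50g]$ with
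$$
\phi(t+50g)\ge4\phi(t)^2.
$$
Otherwise $4\phi(100g+50gi)\le2^{-2^i}$ up to $i$ of order $J^{1-\alpha}$, which is too small.

Let $q\ge c^{2J}$ be the probability that both $B^\pm$ have gain at least $100g$. By Harris' inequality, this event, (R1) and $\{\Phi(B)\ge t+50g\text{ in }\omega^B\}$ hold together with conditional probability at least $\frac12q\phi(t+50g)$. By the BK inequality for the spare weights in $B$, two edge-disjoint competing paths with excess at most $-t$ exist with conditional probability at most $\phi(t)^2$. This last event is independent of the weights in $B^\pm$. Removing it leaves conditional probability at least $\frac14q\phi(t+50g)\ge c^{3J}/4$.

By Lemma~\ref{lma:pieces}, a self-avoiding path competing in $B$ with negative excess leaves the $C_0$ nearest columns with probability at most $Ce^{-cC_0}$. For large $C_0$ the conditional probability of this is at most $\rho:=c^{3J}/8$, outside a set of $\omega^0$ of probability $0.005$.
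\end{proof}

The next lemma is deterministic, and holds equally in a half-space. Write $\pi_V$ for the part of $\pi$ between its first and last visits to $V$, taken to be trivial if there is no visit.

\begin{lma}\label{lma:detour}
Let two environments agree off the edges of $V$, and mark quantities in the second with a prime. Let $a,b$ satisfy $X(a,x)\le g$ and $X(x,b)\le g$ for all $x\in V$, in both environments. Let $\pi^-$ from $0$ to $a$ and $\pi^+$ from $b$ to $z$ avoid $V$, and satisfy
$$
X(\pi^-)+X(\pi^+)\le X(0,z)+g.
$$
Form $\hat\gamma$ by joining $\pi^-$, a best path competing in $V$, and $\pi^+$, using two connections of excess at most $g$ in the second environment. Assume that no $40g$-optimal path from $0$ to $z$ retreats in that environment. Then $\hat\gamma$ is $6g$-optimal there, and every $h$-optimal path $\pi$ with $h\le40g$ satisfies
$$
X'(\pi_V)\le-\Phi'(V)+6g+h.
$$
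\end{lma}

\begin{proof}
Clearly $X'(\hat\gamma)\le X(0,z)+3g-\Phi'(V)$. Let $\pi$ be a path from $0$ to $z$ that visits $V$. Its part before $\pi_V$ can be continued to $z$ through $b$ and $\pi^+$ in the first environment. So this part has excess at least $X(0,z)-g-X(\pi^+)$. In the same way, the part after $\pi_V$ has excess at least $X(0,z)-g-X(\pi^-)$. Hence
$$
X'(\pi)\ge X(0,z)-3g+X'(\pi_V),
$$
and this also holds if $\pi$ avoids $V$. Since $X'(\pi_V)\ge-\Phi'(V)$ for the new geodesic, both claims follow.
\end{proof}

A site is \emph{available} for a geodesic if it is ready, and the geodesic visits $B^-$ and $B^+$ and does not retreat. Unless we say otherwise, the geodesic is $\gamma$.

\begin{lma}\label{lma:available}
On average over $r_0\le i<\nu$, the probability that none of the slabs $i-r_0+1,\ldots,i$ contains an available site is at most $0.04$.
\end{lma}

\begin{proof}
Let $x^-$ and $x^+$ be the first and last vertices of $\gamma$ at level $4D\ell i$. Insert an independent slab $\omega^0$ after slab $i$, shifting everything beyond it to the right. Write $X^0$ for excess in the resulting environment.

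Let $\pi^-$ follow $\gamma$ to $x^-$, take one step forward, and follow a fixed path with fewest edges to $a=x^++\ebf_1$. Let $\zeta$ be the weight of the added edges. Let $\pi^+$ be the shifted part of $\gamma$ after $x^+$, which starts at $b=x^++4D\ell\ebf_1$. Put $\Theta=X(0,z_\nu)-X^0(0,z_{\nu+1})$. The part of $\gamma$ between $x^-$ and $x^+$ has non-negative excess, so
\begin{equation}\label{theta}
X^0(\pi^-)+X^0(\pi^+)\le X^0(0,z_{\nu+1})+\Theta+\zeta.
\end{equation}

We claim that $\Theta+\zeta\le g$ with averaged probability at least $0.99$. By \eqref{K1}, outside an event of probability $o(1)$, the path $\gamma$ does not retreat and $\|x^+-x^-\|_1\le CT(x^-,x^+)+\log^2\ell$. Each piece of $\gamma$ at scale $\ell$ then meets the subpath from $x^-$ to $x^+$ for at most one $i$. So $\sum_iT(x^-,x^+)$ is at most the sum of the heights of the pieces, whose mean is at most $C\nu s$ by Lemma~\ref{lma:pieces}. Off the exceptional event, $\zeta$ thus has averaged mean at most $Cs$.

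Next, \eqref{theta} shows that $-\Theta$ is at most $\zeta$ plus the excess of a bridge from $a$ to $b$ in the new slab. By \eqref{top}, the exceptional event contributes $o(s)$ to $\E|\Theta|$. So Proposition~\ref{prop:glue} gives $\E\Theta_-\le Cs$ on average, and \eqref{nu} gives the same for $\E\Theta_+$. These constants do not depend on $J$ or $m$, and the claim follows for large $g_0$.

Choose a site of the new slab containing $a$ and $b$; this choice is independent of $\omega^0$. Let $\mathcal E_i$ be the event that such a site exists, that $\omega^0$ is good for it, that $\Theta+\zeta\le g$, and that no site in slabs $i-r_0+1,\ldots,i$ is available. Resample as in Lemma~\ref{lma:plant}. The final environment again has the original law. Call a slab \emph{forced} in it if the slab contains a ready site whose boxes $B^-$ and $B^+$ are both visited by every $6g$-optimal path from $0$ to $z_{\nu+1}$.

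Suppose that $\mathcal E_i$ occurs and the resampling succeeds. Apply Lemma~\ref{lma:detour} with $V=B^-\cup B^+$. Since $\Phi'(V)\ge\Phi'(B^-)+\Phi'(B^+)-g$ and $\Phi'(B^\pm)\ge100g$, the ends of $\pi_V$ lie in different boxes for every $6g$-optimal $\pi$. So slab $i+1$ is forced. None of the $r_0$ preceding slabs is forced, because the $6g$-optimal path $\hat\gamma$ agrees with $\gamma$ there.

In any environment, at most $\nu/r_0+2$ slabs are forced without one of their $r_0$ predecessors being forced. Therefore $\rho\sum_iP(\mathcal E_i)\le\nu/r_0+3$, and it suffices to take $r_0$ large.
\end{proof}

Let $B$ be available. Let $a_B$ be the last vertex of $\gamma$ in $B^-$ and $b_B$ its first vertex in $B^+$. By (R1) and (R2), Lemma~\ref{lma:detour} applies to $\omega$ and $\omega^B$, with $V=B$ and with $\pi^\pm$ the parts of $\gamma$ before $a_B$ and after $b_B$. We obtain a path $\hat\gamma_B$ that is $6g$-optimal in $\omega^B$. It differs from $\gamma$ only by a \emph{detour} from $a_B$ to $b_B$. The detour stays in the slab, within $C_0$ columns of $B$, and saves at least $97g$. By (R3), any two $40g$-optimal paths in $\omega^B$ visit $B$ and share an edge of the slab.

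Call a slab a \emph{lock} if any two $40g$-optimal paths from $0$ to $z_\nu$ share an edge in it. Thus the slab of $B$ is a lock in $\omega^B$. We also have, for a given environment $\omega'$ and a given slab,
\begin{equation}\label{list}
\#\{B:B\text{ is available in }(\omega')^B\}\le(2C_0+3)^d.
\end{equation}
Indeed, if $B_1$ and $B_2$ are two such sites, then $\hat\gamma_{B_1}$ is $6g$-optimal in $\omega'$, and so must visit $B_2$.

Let $r=m^2$. Call an available site $B$ \emph{bad} if, in $\omega^B$, there is no lock among the $r$ slabs before it, or none among the $r$ slabs after it. In any environment at most $2(\nu/r+1)$ locks are isolated in this way. Switches preserve the measure, so \eqref{list} gives
\begin{equation}\label{bad}
\E\,\#\{\text{bad sites}\}\le2(2C_0+3)^d(\nu/r+1)+o(1)=O(m).
\end{equation}

\begin{lma}\label{lma:local}
Let $U$ be a set of available sites, none of them bad, at least $5r$ slabs apart. Then the geodesic $\gamma'$ from $0$ to $z_\nu$ in $\omega^U$ agrees with $\gamma$ at distance more than $r+1$ slabs from $U$.
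\end{lma}

\begin{proof}
Let $B\in U$ be a box visited by $\gamma'$, and let $B_0$ and $B_1$ be the previous and next boxes of $U$ that it visits. Let $\pi$ be the part of $\gamma'$ from its last vertex $x$ in $B_0$ to its first vertex $y$ in $B_1$. If either box does not exist, use the endpoint of $\gamma'$ and omit the corresponding bridges below.

One route from $x$ to $y$ in $\omega^U$ takes a bridge to $b_{B_0}$, follows $\gamma$ with all detours of $U$ up to $a_{B_1}$, and takes a bridge to $y$. So the excess of $\pi$ is at most $2g$ more than that of $\hat\gamma_B$ between $b_{B_0}$ and $a_{B_1}$ in $\omega^B$. Note that $\pi$ has the same weight in $\omega^U$ and $\omega^B$.

In $\omega^B$, extend $\pi$ by bridges from $a_{B_0}$ to $x$ and from $y$ to $b_{B_1}$, and then along $\gamma$ in both directions. By (R1) and (R2), the result is within $6g$ of $\hat\gamma_B$, and hence is $12g$-optimal. It therefore meets $\hat\gamma_B$ in a lock on each side of $B$. So $\gamma'$ meets $\gamma$ within $r$ slabs on each side of every box of $U$ that it visits.

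Consider a stretch of $\gamma'$ from the meeting point after one such box to the meeting point before the next, or an initial or final stretch. It uses no switched edge, so it weighs at least as much as the corresponding stretch of $\gamma$ in $\omega$. If $\gamma$ passed a site of $U$ there, the detours would give a strictly lighter path in $\omega^U$. Hence neither stretch uses a switched edge, and they coincide by uniqueness of geodesics.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:records}}]
After an offset of fewer than $10r$ slabs, form $m$ consecutive blocks of $10r$ slabs. Let $\omega_t$ consist of the variables in block $t$, and let $\omega_0$ and $\omega_{m+1}$ hold those to the left and right of all blocks. Each block has two \emph{windows} of $r_0$ slabs, ending at its slabs number $2r$ and $6r$.

Average over the offset. By Lemma~\ref{lma:available}, the expected number of windows without an available site is at most $m/10$. By \eqref{bad}, the probability that some window contains a bad site is $O(1/m)$. Fix an offset for which both quantities are at most three times these bounds.

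If the second window of block $t$ contains an available site, let $A_t$ be the first vertex of $\gamma$ at the last level of slab number $4r$ of the block. Otherwise let $A_t$ be blank. Let $\theta_t$ switch the first site of the first window that is available for the half-space geodesic to $A_t$. Let it be idle if $A_t$ is blank or there is no such site. The expected number of idle switches is at most $m/3$.

Put $Y=(X(0,z_\nu)-Cm^{3\alpha}s)/g$. Let $\Gc$ be the event that $Y\le0$, that no window contains a bad site, and that the discarded event does not occur. By \eqref{top} we can choose $C$ so that $P(\Gc)\ge1-\delta$. On $\Gc$, condition \emph{c)} of Proposition~\ref{prop:entropy} follows from Lemma~\ref{lma:local} and the savings of the detours. Condition \emph{b)} follows from \eqref{list}, applied in the half-space with target $A_t$.

For \emph{a)}, let $t'\le t$ be the last time at which $A_{t'}$ is not blank. Let $B$ be an available site in the second window of block $t'$, and let $x$ be the start of the best path competing in $B$ in $\omega^B$. Let $\pi$ be the geodesic from $0$ to $x$ in $\omega^B$, within the half-space that ends with block $t'$. It is determined by $B$ and $\omega_{\le t}$.

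Replacing the part of $\hat\gamma_B$ before $x$ by $\pi$ gives a $6g$-optimal path. So $\pi$ meets $\gamma$ in a lock at most $r$ slabs before $B$. Up to this point both paths avoid $B$, so they coincide. Hence $A_{\le t}$ is determined by $B$ and $\omega_{\le t}$. Counting also the all-blank sequence, the list has at most $1+mr_0(2m^4+2)^{d-1}\le m^{5d}$ entries.

Proposition~\ref{prop:entropy} and \eqref{top} now give $m^\delta\le Cm^{3\alpha}\log m$. Since $\alpha=\delta/4$, this is false for large $m$.
\end{proof}

We will use Proposition~\ref{prop:records} through the following consequence.

\begin{cor}\label{cor:lower}
For large $\ell$, all $n\ge C\ell$ and all $W(\ell)\le K\le\infty$,
$$
P\big(X_K(n)\le-cS(\ell)\,n/\ell\big)\ge e^{-Cn/\ell}.
$$
In particular, $\sd T_K(n)\asymp S(n)$ for large $n$ and $K\ge\epsilon W(n)$, with constants depending on $\epsilon$.
\end{cor}

\begin{proof}
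Take a record $\ell_0\in[c\ell,\ell]$. Cover all but $O(\ell)$ of the distance by the path of Lemma~\ref{lma:highway}, so that $j\asymp n/\ell$. Join its ends to $0$ and $n\ebf_1$ by two bridges at scale $\ell_0$, and apply Harris' inequality. For the second statement take $\ell\asymp n$, and use $\E X_K(n)\ge0$ together with Corollary~\ref{cor:upper}.
\end{proof}

\section{Asymptotics on tubes}\label{sec:tube}

Let $K$ be large, let $L$ be the largest power of two with $W(L)\le K$, and put $s=S(L)$. Then $W(L)\asymp K$. We first prove Theorem~\ref{thm:unif} with $L$ and $s$ in place of $L_K$ and $s_K$.

Let $F(a,b)$ be the least excess of a path in the tube from level $a$ to level $b$, and write $F_n=F(0,n)$. The variable $F(a,b)$ depends only on the edges that lie between these levels and are not contained in either of them. Disjoint intervals therefore give independent variables.

\begin{lma}\label{lma:additive}
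For all $a\le b\le b'$ and all $n$,
$$
\|F(a,b')-F(a,b)-F(b,b')\|\le Cs\quad\text{and}\quad\|X_K(n)-F_n\|\le Cs.
$$
\end{lma}

\begin{proof}
Let $L'$ be a large constant multiple of $L$. For each pair of vertices at levels $b$ and $b+L'$, take the least excess of a bridge between them in the tube. Let $\Delta(b)$ be the largest of these values minus $F(b,b+L')$. The cross-section is covered by boundedly many columns of width $W(L)$, so Proposition~\ref{prop:glue} and Lemma~\ref{lma:pieces} give $\|\Delta(b)\|\le Cs$.

The function $F$ is superadditive. If $b'-b\ge L'$, we may join optimal paths for $F(a,b)$ and $F(b+L',b')$ by a bridge. This gives
$$
0\le F(a,b')-F(a,b)-F(b,b')\le\Delta(b).
$$
If $b-a\ge L'$, the same holds with $\Delta(b-L')$. Similarly, $0\le X_K(n)-F_n\le\Delta(0)+\Delta(n-L')$ for $n\ge2L'$. In the remaining cases all lengths are at most $2L'$. Each term then has norm at most $Cs$, by Corollary~\ref{cor:upper} and Lemma~\ref{lma:pieces}.
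\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:unif}}]
\emph{Mean and variance.} Lemma~\ref{lma:additive} gives $|\E F_{2n}-2\E F_n|\le Cs$ and $|\sd F_{2n}-\sqrt2\sd F_n|\le Cs$. Divide by $2n$ and $\sqrt{2n}$ respectively, and sum along $n,2n,4n,\ldots$ We obtain, for all $n$,
\begin{equation}\label{moments}
|\E F_n-(\mu_K-\mu)n|\le Cs\quad\text{and}\quad|\sd F_n-\sigma_K\sqrt n|\le Cs.
\end{equation}
This proves \emph{b)}. Taking $n=L$ gives $\mu_K-\mu\le Cs/L$ and $\sigma_K^2\le Cs^2/L$.

For the lower bound on $\sigma_K$, take an interval $[a,b]\subset[L',n-L']$ of length $jL$. Let $\omega_{ab}$ denote the weights on which $F(a,b)$ depends, as described above. We have
$$
0\le F_n-F(0,a)-F(a,b)-F(b,n)\le\Delta(a-L')+\Delta(b),
$$
and only $F_n$ and $F(a,b)$ depend on $\omega_{ab}$. Hence $\E[F_n\mid\omega_{ab}]-\E F_n$ differs from $F(a,b)-\E F(a,b)$ by at most $Cs$. By \eqref{moments}, $\E F(a,b)\ge-Cs$. By Corollary~\ref{cor:lower}, $F(a,b)\le-cjs$ with probability at least $e^{-Cj}$. For a large constant $j$, it follows that $\Var\E[F_n\mid\omega_{ab}]\ge cs^2$. The centred conditional expectations for disjoint intervals are projections onto orthogonal subspaces. So $\Var F_n\ge cs^2n/L$ for large $n$, and $\sigma_K^2\asymp s^2/L$.

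\emph{Normal approximation.} Halve $[0,n]$ repeatedly, up to rounding, into $2^k$ intervals. Let $\Sigma_k$ be the sum of their centred values of $F$. The $2^j$ errors made at generation $j$ are independent, and each has norm at most $Cs$. Consequently
\begin{equation}\label{dyadic}
\|F_n-\E F_n-\Sigma_k\|_{L^4}\le C\sum_{j<k}2^{j/2}s\le C2^{k/2}s.
\end{equation}
Taking $2^k\asymp n/L$ shows that $\|F_n-\E F_n\|_{L^4}\le Cs\sqrt{n/L}$ for $n\ge L$.

Part \emph{c)} is now immediate if $n\asymp L$. If $n/L$ is large, take $2^k\asymp\sqrt{n/L}$. The summands of $\Sigma_k$ are independent, and both their standard deviations and their $L^4$-norms are of order $2^{k/2}s$. By the Berry--Esseen theorem for the Wasserstein distance, $\Sigma_k/\sd\Sigma_k$ is within $C2^{-k/2}$ of $\chi$. Since $\sigma_K\sqrt n\asymp2^ks$, the errors in \eqref{moments}, \eqref{dyadic} and Lemma~\ref{lma:additive} add at most $C2^{-k/2}$. This proves \emph{c)}.

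\emph{The time constant.} The tube of width $4K$ contains two disjoint copies of the tube of width $K$. By Lemma~\ref{lma:doubling} and Corollary~\ref{cor:upper}, its values of $L$ and $s$ are comparable to ours. Let $n/L$ be a large constant. By the normal approximation, the minimum of two independent copies of $F_n$ has mean at most $\E F_n-cs\sqrt{n/L}$. Applying \eqref{moments} to both widths, we find
\begin{equation}\label{gap}
\mu_K-\mu\ge\mu_K-\mu_{4K}\ge cs/L.
\end{equation}
This completes \emph{a)}.

\emph{Identifying the scales.} By \eqref{gap}, part \emph{b)} and Chebyshev's inequality, $P(T_{4K}(n)<T_K(n))>1/2$ for all $n\ge CL$. So $\Wc(n)>K$ for these $n$. Together with Lemma~\ref{lma:doubling} and Corollary~\ref{cor:upper}, this gives
\begin{equation}\label{width}
\Wc(n)\asymp W(n)\quad\text{and}\quad L_K\asymp L.
\end{equation}
Corollary~\ref{cor:lower} then gives $s_K\asymp s$, so \emph{a)}, \emph{b)} and \emph{c)} hold as stated.

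For \emph{d)}, recall from \eqref{basic} that $s\le CK$ and $K\le CL$. \citet{CD13} proved that $\Var T_K(n)\ge cn/K^{d-1}$ under \eqref{ass}. Hence $cK^{1-d}\le\sigma_K^2\le CK^2/L$, that is, $L\le CK^{d+1}$. \citet{DHS15} proved that $\Var T_\infty(n)\le Cn/\log n$ whenever $P(\tau_e=0)<p_c(d)$ and $\E[\tau_e^2\log_+\tau_e]<\infty$. So \emph{a)} gives $\sigma_K^2\le C/\log L_K\le C/\log K$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}, sufficiency}]
Passing to subsequences, we may assume that $K_n$ is constant or tends to infinity. The first case is the theorem of \citet{A15}. In the second, \eqref{width} gives $W(L_{K_n})/W(n)\to0$. By Lemma~\ref{lma:doubling} this implies $L_{K_n}/n\to0$, and Theorem~\ref{thm:unif} applies.
\end{proof}

\section{No Gaussian limit on wider tubes}\label{sec:converse}

To be fast, the infection needs only one favourable route. To be slow, it must be delayed on many disjoint routes. On a wide tube this asymmetry survives in the limit.

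\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}, necessity}]
Suppose that $K_n\ge\epsilon W(n)$ along a subsequence, and write $X_n=X_{K_n}(n)$. Let $M$ be a large power of two, and let $\ell$ be the largest power of two not exceeding $n/M$. By Corollaries~\ref{cor:upper} and~\ref{cor:lower}, for large $n$,
\begin{equation}\label{left}
P\big(X_n\le-cMS(\ell)\big)\ge e^{-CM}.
\end{equation}
We claim that there is a constant $C_1$ such that for every $k\ge1$, all large $M$, and then all large $n$,
\begin{equation}\label{right}
P\big(X_n\ge(C_1+2)MS(\ell)\big)\le C(k)e^{-kM}.
\end{equation}

By Corollary~\ref{cor:upper}, for large $M$ the tube contains $k$ disjoint tubes of width $W(\ell)$ within distance $2kW(\ell)$ of the axis. In each of them, join two fixed points at levels $\lambda\ell$ and $n-\lambda\ell$ by at most $2M$ bridges at scale $\ell$. Here $\lambda=\lambda(k)$ is a large integer. Alternate bridges are independent. By the exponential Markov inequality, their total excess exceeds $C_1MS(\ell)$ with probability at most $e^{-M}$. So this happens in all $k$ tubes with probability at most $e^{-kM}$.

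Next choose $\ell'$, with $\ell/\ell'$ depending only on $k$, such that $u(\ell')\le S(\ell)/(2k)$ in Proposition~\ref{prop:glue}. This is possible by \eqref{basic}. If $\lambda$ is large, each of the $2k$ fixed points is joined to $0$ or $n\ebf_1$, respectively, by at most $C(k)$ bridges at scale $\ell'$. By the Cauchy--Schwarz inequality, the excess $\zeta$ of such a connection satisfies $\E e^{k\zeta/S(\ell)}\le C(k)$. Hence $P(\zeta\ge MS(\ell))\le C(k)e^{-kM}$, and \eqref{right} follows.

Assume now that the central limit theorem holds. By Corollaries~\ref{cor:upper} and~\ref{cor:lower}, along a further subsequence $X_n/S(n)$ converges in distribution to a non-degenerate Gaussian variable. We may also assume that $MS(\ell)/S(n)$ converges to some $x_M\in(0,\infty)$ for each $M$. Then \eqref{left} gives $x_M^2\le CM$. But \eqref{right}, with $k$ arbitrary, gives $x_M^2/M\to\infty$. This is a contradiction.
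\end{proof}

\end{document}
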